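\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\lE}{\mathbb{E}^{\log}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\bX}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
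\newcommand{\norm}[1]{\Vert #1\Vert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A Hal\'asz inequality for correlations]{A Hal\'asz inequality for correlations of multiplicative functions along deterministic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the logarithmically averaged correlations of $\ell$ multiplicative functions along a deterministic and totally ergodic sequence by $e^{-M/\ell}$, up to a factor polynomial in $M$. Here $M$ is the squared pretentious distance from the product of the functions to the Dirichlet characters. The exponent $1/\ell$ is best possible. In particular, the correlations vanish whenever this distance is infinite, while the theorems of Frantzikinakis and of Tao and Ter\"av\"ainen require it to diverge at the largest possible rate. We also show that zero entropy and total ergodicity are both necessary, which disproves the expected extension to all deterministic sequences. The proof uses an entropy bound for dual functions to pass to a Poisson model of the prime factors, where the estimate follows from the Cauchy--Schwarz inequality.
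\end{abstract}

\maketitle

\section{Introduction and main results}

Chowla's conjecture predicts that the correlations of the Liouville function $\lambda$ vanish. For logarithmic averages, this was proved for two shifts by Tao \cite{T} and for an odd number of shifts by Tao and Ter\"av\"ainen \cite{TT1}. Frantzikinakis \cite[Theorem~1.1]{F} carried these results over to $\lambda\circ a$, where $a$ is any deterministic and totally ergodic sequence, such as $a(n)=[n\sqrt2]$.

The odd order case is an instance of a general criterion. Let $f_1,\ldots,f_\ell$ be multiplicative functions of modulus at most $1$, with product $G$. It is shown in \cite{F}, and in \cite{TT1} for $a(n)=n$, that
\begin{equation}\label{E:vanish}
\lE_{m\in\N}\prod_{j=1}^\ell f_j(a(m+n_j))=0,
\end{equation}
provided that for every Dirichlet character $\chi$
\begin{equation}\label{E:weak}
\limsup_{X\to\infty}\frac1{\log\log X}\sum_{p\le X}\frac{1-\Re(G(p)\overline{\chi(p)})}{p}>0.
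\end{equation}
When $\ell=1$, Hal\'asz's theory gives much more. It is enough that the sum diverges, however slowly, and if it converges, then the average is exponentially small in its value. For higher correlations, the closest result that we know in this direction is due to Klurman, Mangerel, and Ter\"av\"ainen \cite{KMT}. For $a(n)=n$ and special tuples, for instance an odd number of copies of one real valued function, they relax \eqref{E:weak} to divergence. Their conclusion is that the unweighted correlations tend to $0$ along a set of scales of full upper doubly logarithmic density, which does not imply \eqref{E:vanish}.

The main purpose of this article is to prove both parts of Hal\'asz's statement for all $\ell$, all tuples, and all deterministic and totally ergodic sequences, with the optimal exponential rate. We then determine for which dynamics of the sequence $a$ such a criterion can hold.

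\subsection{Definitions and notation}
We write $[X]:=\N\cap[1,X]$, and $\U$ is the closed unit disc. The symbols $\E_{n\in A}$ and $\lE_{n\in A}$ denote averages over a finite set $A$ with weights $1$ and $1/n$. Their limits along the intervals $[X]$ are $\E_{n\in\N}$ and $\lE_{n\in\N}$, and $\lE_{n\in\bX}$ is the limit along a given sequence $\bX=([X_k])$ with $X_k\to\infty$. The letter $p$ denotes a prime and $\chi$ a Dirichlet character. Implied constants depend only on $\ell$.

Multiplicative functions take values in $\U$ and vanish on $\Z\setminus\N$. We put
$$
\D(f,g;X)^2:=\sum_{p\le X}\frac{1-\Re(f(p)\overline{g(p)})}{p},\qquad \D(f,g):=\D(f,g;\infty),
$$
and write $f\sim g$ if $\D(f,g;X)^2=o(\log\log X)$. Thus \eqref{E:weak} says that $G\nsim\chi$. The function $f$ is \emph{aperiodic} if $\D(f,\chi n^{it})=\infty$ for all $\chi$ and all $t\in\R$. It is \emph{strongly aperiodic} if $\min_{|t|\le X}\D(f,\chi n^{it};X)\to\infty$ for all $\chi$.

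A $k$-tuple of sequences in $\U$, extended by zero, is a point $b$ of $(\U^k)^\Z$. An \emph{F-system} of the tuple is the shift $S$ on this space, equipped with a weak-star limit point of the measures $\lE_{m\in[X]}\delta_{S^mb}$.

\begin{definition}[\cite{F}]
Let $a\colon\N\to\N$ be strictly increasing, with range $A$ of positive density. We call $a$ \emph{deterministic} if every F-system of $\one_A$ has zero entropy, and \emph{totally ergodic} if every F-system of $\one_A$ is totally ergodic.
\end{definition}

\subsection{Correlations along deterministic sequences}

\begin{theorem}\label{T:main}
Let $a\colon\N\to\N$ be deterministic and totally ergodic, with range of density $\alpha$. Let $f_1,\ldots,f_\ell\colon\N\to\U$ be multiplicative, let $n_1,\ldots,n_\ell\in\N$, and put
$$
\delta:=\limsup_{X\to\infty}\Big|\lE_{m\in[X]}\prod_{j=1}^\ell f_j(a(m+n_j))\Big|,\qquad M:=\inf_\chi\D(f_1\cdots f_\ell,\chi)^2.
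$$
If $M=\infty$, then $\delta=0$. If $M<\infty$, then
\begin{equation}\label{E:main}
\delta\ll (M+\log H)^{2/\ell}\,e^{-M/\ell},\qquad H:=3+\alpha^{-1}\max_{i,j}|n_i-n_j|.
\end{equation}
In the latter case we also have $\delta\ll q^{-\eta}$, where $q$ is the conductor of the primitive character at finite distance from $f_1\cdots f_\ell$, and $\eta>0$ depends only on $\ell$.
\end{theorem}

\begin{remarks}
$\bullet$ To our knowledge, both the vanishing criterion and \eqref{E:main} are new already for $a(n)=n$.

$\bullet$ Nothing is assumed about the individual functions. Elliott's conjecture, in the corrected form of \cite{MRT}, makes no prediction when none of the $f_j$ is strongly aperiodic, and Theorem~\ref{T:main} applies to these tuples too.
\end{remarks}

Neither the hypothesis $M=\infty$ nor the exponent $1/\ell$ can be improved.

\begin{proposition}\label{P:sharp}
With the notation of Theorem~\ref{T:main}, the following hold.
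\begin{enumerate}[(i)]
\item Let $\ell\ge2$, $a(n)=n$, and $n_j=j$. Every multiplicative function at finite distance from a Dirichlet character has a factorization $f_1\cdots f_\ell$ with $\delta>0$.
\item For every $\ell$, every $a$ as in the theorem, all distinct $n_1,\ldots,n_\ell$, and every $M_0>0$, there is a sequence of tuples for which $M\to M_0$ and $\delta\to e^{-M_0/\ell}$.
\end{enumerate}
\end{proposition}

At almost all scales we can dispense with the logarithmic weights.

\begin{theorem}\label{T:cesaro}
Let $a$ be deterministic and totally ergodic, and let $f_1,\ldots,f_\ell\colon\N\to\U$ be multiplicative functions with aperiodic product. For all $n_1,\ldots,n_\ell\in\N$ there is a set $\mathcal X$ of logarithmic density $0$ such that
$$
\lim_{X\to\infty,\,X\notin\mathcal X}\E_{m\in[X]}\prod_{j=1}^\ell f_j(a(m+n_j))=0.
$$
The hypothesis on the product can be omitted if $\ell=2$, $n_1\ne n_2$, and one of $f_1,f_2$ is strongly aperiodic.
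\end{theorem}

For $a(n)=n$, the first statement was proved in \cite{TT2} under the stronger hypothesis that $f_1\cdots f_\ell\nsim\chi n^{it}$ for all $\chi$ and $t$. The second statement for $a(n)=n$ is also from \cite{TT2}, and the recent preprint \cite{O} removes the exceptional set in that case.

A remark following \cite[Theorem~1.1]{F} expresses the expectation that \eqref{E:weak} implies \eqref{E:vanish} for all deterministic sequences, and singles out the ergodic ones as a first step. This fails even for ergodic sequences. Let $a(n)=3n+1$ if $\cos\log n\ge0$, and $a(n)=3n+2$ otherwise. The only F-system of its range is a rotation on three points. The function $f(n)=(\frac n3)n^i$ satisfies \eqref{E:weak}, but $\lE_{n\in\N}f(a(n))=3^i\cdot2/\pi$. In fact, every system excluded from Theorem~\ref{T:main} gives rise to a counterexample.

\begin{theorem}\label{T:converse}
Let $\nu$ be a shift invariant probability measure on $\{0,1\}^\Z$ that gives no mass to the zero sequence. Suppose that $\nu$ has positive entropy or is not totally ergodic. Then there exist a strictly increasing sequence $a$, with $\one_{a(\N)}$ generic for $\nu$, and multiplicative functions $f_1,\ldots,f_\ell$, for some $\ell$, such that $f_1\cdots f_\ell\nsim\chi n^{it}$ for all $\chi$ and $t$, and \eqref{E:vanish} fails for $n_j=j$.
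\end{theorem}

\subsection{Sign patterns}
The next result extends \cite[Theorem~1.6]{F} to all aperiodic functions. It contains the odd order logarithmic Elliott conjecture for a single real valued function.

\begin{corollary}\label{C:sign}
Let $a$ be deterministic and totally ergodic, and let $f\colon\N\to[-1,1]$ be multiplicative and aperiodic. Then \eqref{E:vanish} holds for $f_1=\cdots=f_\ell=f$ and every odd $\ell$. If $f$ takes the values $\pm1$ and $n_1,n_2,n_3$ are distinct, then $(f(a(m+n_j)))_{j=1}^3$ equals each of the eight sign patterns on a set of logarithmic density $1/8$.
\end{corollary}

\subsection{Proof strategy}
An identity from \cite{F} reduces Theorem~\ref{T:main} to fixed shifts. The structure theorem of \cite{TT1} then lets us average over the patterns $m+h_1r,\ldots,m+h_\ell r$. The new work is the estimate for this average in Section~\ref{S:core}.

We write each $f_j$ as an average of dilates of its restriction to integers free of certain large primes, with a Poisson distributed dilation factor. We then replace these restrictions by bounded functions that have few approximate words. On such functions, a typical dilation acts almost like a measure preserving transformation. Finally, the functions are removed one at a time by the Cauchy--Schwarz inequality. Each step changes the intensity of a Poisson process from $t$ to $t/(1+t)$, and this is the source of the exponent $1/\ell$.

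Several ingredients are borrowed. The use of Hoeffding's inequality to show that a sequence with few words is insensitive to divisibility by most primes comes from \cite{T}; see also \cite{TT2}. Replacing a function by one built from a dual function is a common device, used for example in \cite{PP}. Our bound for the number of words combines Maurey's sampling argument with a splitting into digits familiar from private information retrieval \cite{CGKS}; see \cite{BL} for the link between dual functions and codes. The proof of Theorem~\ref{T:converse} adapts a construction from \cite[Appendix~B]{MRT} and an idea of Kamae \cite{K}. Gomilko, Lema\'nczyk, and de la Rue \cite{GLR} had shown that the functions of \cite{MRT} correlate with some deterministic weight.

\subsection{Some open problems}
The upper bound \eqref{E:main} and the examples of Proposition~\ref{P:sharp} differ by a polynomial factor. It comes from the primes up to $(H/\delta)^{O(1)}$, which our argument discards.

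\begin{problem}
Can the factor $(M+\log H)^{2/\ell}$ be removed from \eqref{E:main}?
\end{problem}

Our results say nothing about the even order correlations of $\lambda$, for which $M=0$. Also, our zero entropy counterexamples do not involve strongly aperiodic functions. For those functions, the extension to all deterministic sequences is a form of the logarithmic Sarnak conjecture, which we do not address.

\section{Background in ergodic theory and number theory}

\subsection{Furstenberg systems}
Part (i) below is due to Frantzikinakis and Host \cite{FH1,FH2}; see \cite[Theorem~3.3]{F}. Part (ii) is \cite[Theorem~3.1]{F}.

\begin{theorem}\label{T:F}
Let $f_1,\ldots,f_\ell$ be multiplicative.
\begin{enumerate}[(i)]
\item Every F-system of $(f_1,\ldots,f_\ell)$ is disjoint from every totally ergodic system of zero entropy.
\item If $a$ is deterministic and totally ergodic, then each sequence of intervals $([X_k])$ has a subsequence $\bX$ such that, for all $n_1,\ldots,n_\ell\in\N$, the following limits exist and
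$$
\lE_{m\in\bX}\prod_{j=1}^\ell f_j(a(m+n_j))=\lE_{n\in\bX}\lE_{m\in\bX}\prod_{j=1}^\ell f_j(m+a(n+n_j)).
$$
\end{enumerate}
\end{theorem}

\subsection{Multiplicative functions}
Fix a non-principal ultrafilter $\mathcal U$ on $\N$. A \emph{logarithmic mean} is a functional on bounded sequences of the form
$$
\bL_mF(m):=\lim_{k\to\mathcal U}\lE_{x_k/\omega_k\le m\le x_k}F(m),\qquad 1\le\omega_k\le x_k,\quad\omega_k\to\infty.
$$
It is positive and translation invariant, and $\bL_mF(dm)=\bL_m\,d\one_{d\mid m}F(m)$ for $d\in\N$. Given multiplicative functions $f_1,\ldots,f_\ell$ and integers $h_1,\ldots,h_\ell$, we put
$$
G:=f_1\cdots f_\ell,\quad c(r):=\bL_m\prod_{j=1}^\ell f_j(m+h_jr),\quad C(X):=\E_{m\in[X]}\prod_{j=1}^\ell f_j(m+h_j).
$$

\begin{theorem}[{\cite[Theorem~1.1]{TT1}}]\label{T:TT1}
If $G\nsim\chi$ for every $\chi$, then $c=0$. If $G\sim\chi$, then $c$ is a uniform limit of periodic functions $c_i$ such that $c_i(rs)=c_i(r)\chi(s)$ whenever $s$ is coprime to the periods of $c_i$ and $\chi$.
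\end{theorem}

In the second case, for every $\varepsilon>0$ there is therefore a multiple $V$ of the modulus of $\chi$ such that
\begin{equation}\label{E:iso}
|c(r)-\chi(r)c(1)|\le\varepsilon\quad\text{whenever }(r,V)=1.
\end{equation}

\begin{theorem}[{\cite[Corollaries~1.8 and 1.13, Theorem~1.19]{TT2}}]\label{T:TT2}
There is a set $\mathcal X_0$ of logarithmic density $0$ such that the following hold as $X\to\infty$ outside $\mathcal X_0$.
\begin{enumerate}[(i)]
\item If $G\nsim\chi n^{it}$ for all $\chi$ and $t$, then $C(X)\to0$. The same holds if $\ell=2$, $h_1\ne h_2$, and one of $f_1,f_2$ is strongly aperiodic.
\item If $G\sim\chi n^{it}$, then $C(X)-u^{it}C(X/u)\to0$ for every rational $u>0$.
\end{enumerate}
\end{theorem}

\section{Proof of results about deterministic sequences}

\subsection{Reduction to fixed shifts}
We deduce Theorems~\ref{T:main} and \ref{T:cesaro} from the following statement, in which $M$ is as in Theorem~\ref{T:main}.

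\begin{theorem}\label{T:fixed}
Let $\bL$ be a logarithmic mean, and let $H\ge3$ satisfy $|h_i-h_j|\le H$ for all $i,j$. If $c(1)\ne0$, then $\D(G,\chi)<\infty$ for some primitive character $\chi$, of conductor $q$ say, and
$$
|c(1)|^\ell\ll(M+\log H)^2e^{-M},\qquad |c(1)|\ll q^{-\eta},
$$
where $\eta>0$ depends only on $\ell$.
\end{theorem}

By the triangle inequality for $\D$, the character $\chi$ is determined by $G$.

\begin{proof}[Proof of Theorem~\ref{T:main} assuming Theorem~\ref{T:fixed}]
Apply Theorem~\ref{T:F}(ii) to a sequence of intervals that realizes the upper limit $\delta$. For each $n$, the inner average on the right is covered by Theorem~\ref{T:fixed}, with
$$
H_n:=3+a(n+\max_jn_j)-a(n+\min_jn_j)
$$
in place of $H$. This gives the first and the last assertion. Since $a(n)/n\to1/\alpha$, telescoping shows that $H_n$ has mean value $H$. The function $x\mapsto(M+\log x)^2$ is concave on $[3,\infty)$, so the inequalities of H\"older and Jensen give
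$$
\delta^\ell\ll e^{-M}\limsup_{X\to\infty}\lE_{n\in[X]}(M+\log H_n)^2\le e^{-M}(M+\log H)^2.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cesaro} assuming Theorem~\ref{T:fixed}]
Call a bounded sequence $\Phi$ \emph{negligible} if $\lE_{X\in\N}|\E_{m\in[X]}\Phi(m)|=0$. Equivalently, its averages tend to $0$ outside a set of logarithmic density $0$.

We first show that $\Phi(m):=\prod_jf_j(m+h_j)$ is negligible, assuming $h_1\ne h_2$ in the two-point case. By Theorem~\ref{T:TT2}(i), we may suppose that $G$ is aperiodic and $G\sim\chi n^{it}$. Fix $\omega>1$. The functions $u\mapsto C(X/u)$ are asymptotically equicontinuous, so Theorem~\ref{T:TT2}(ii) holds uniformly for real $u\in[1,\omega]$. For large $X\notin\mathcal X_0$, partial summation then gives
$$
\sum_{X/\omega\le m\le X}\frac{\Phi(m)}{m^{1+it}}=(1+it)X^{-it}C(X)\log\omega+O(1).
$$
Suppose that $C(X)$ does not tend to $0$ outside $\mathcal X_0$. Letting $\omega$ grow slowly, we obtain a logarithmic mean for which the correlation of $f_1n^{-it},f_2,\ldots,f_\ell$ is non-zero. Since $G$ is aperiodic, this contradicts Theorem~\ref{T:fixed}.

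Next, let $A:=a(\N)$ and $w(m):=\phi(S^m\one_A)$ with $\phi$ continuous. We claim that $\Phi w$ is negligible. Choose unimodular numbers $\epsilon_X$ with $\epsilon_X\E_{m\in[X]}\Phi(m)w(m)\ge0$, and put $\vartheta(m):=m\sum_{X\ge m}\epsilon_XX^{-2}$. Then $|\vartheta|\le2$, $\vartheta(m+1)-\vartheta(m)\to0$, and every bounded $\Psi$ satisfies
$$
\lE_{X\in[Y]}\epsilon_X\E_{m\in[X]}\Psi(m)=\lE_{m\in[Y]}\vartheta(m)\Psi(m)+o(1).
$$
So $\vartheta\Phi$ has logarithmic average $0$, and we need the same for $\vartheta\Phi w$.

Let $\rho$ be the measure of an F-system of $(f_1,\ldots,f_\ell,\one_A,\vartheta/2)$. Let $\mu$ and $\nu$ be its marginals corresponding to $(f_1,\ldots,f_\ell)$ and to $\one_A$. We use the same letters for sequences and for the functions that they define on this system. The function $\vartheta$ is invariant, so it is a linear combination of invariant functions $\psi$ with $0\le\psi\le1$. Let $\rho_\psi$ be the projection of $\psi\rho$ that forgets the last component. Its marginals are a measure $\mu_\psi\le\mu$ and, by ergodicity, a multiple of $\nu$. Hence $\rho_\psi+(\mu-\mu_\psi)\times\nu$ is a joining of $\mu$ and $\nu$, and Theorem~\ref{T:F}(i) gives $\rho_\psi=\mu_\psi\times\nu$. Therefore $\int\vartheta\Phi w\,d\rho=\int w\,d\nu\int\vartheta\Phi\,d\rho=0$, which proves the claim.

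Finally, for $h\in\N^\ell$ let $w_h$ be the indicator of the set of those $a(m)$ for which $a(m+n_j)=a(m)+h_j$ for all $j$. It has the form just considered, and
$$
\sum_{m\le X}\prod_jf_j(a(m+n_j))=\sum_h\sum_{n\le a(X)}w_h(n)\prod_jf_j(n+h_j).
$$
For large $X$, Markov's inequality shows that the terms with $\max_jh_j>T$ contribute $O(HX/T)$. The finitely many other sequences on the right are negligible, and $a(X)=X/\alpha+o(X)$. We conclude by letting $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:sign}]
For odd $\ell$ we have $|f^\ell-f|\le1-|f|^\ell$, so $\D(f^\ell,\chi)<\infty$ would imply $\D(f,\chi)<\infty$. Thus Theorem~\ref{T:main} applies with $M=\infty$. A real valued aperiodic function is strongly aperiodic \cite[Appendix~C]{MRT}, so its two-point logarithmic correlations along $a$ vanish by Theorem~\ref{T:cesaro} and partial summation. Now expand $\prod_{j=1}^3\frac12(1\pm f(a(m+n_j)))$.
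\end{proof}

\subsection{Reduction to large primes}
Theorem~\ref{T:fixed} follows from the next two results.

\begin{lemma}\label{L:conductor}
If $G\sim\chi$, where $\chi$ is primitive of conductor $q$, then $|c(1)|\ll q^{-\eta}$ for some $\eta=\eta(\ell)>0$.
\end{lemma}

\begin{proposition}\label{P:core}
Suppose that $h_1,\ldots,h_\ell$ are distinct, that $|h_i-h_j|\le H$ with $H\ge3$, and that $G\sim\chi$ for a character $\chi$ modulo $q$. Then for every integer $K\ge\max(H,q)$,
$$
|c(1)|\le\exp\Big(-\frac1\ell\sum_{p>K^{48\ell}}\frac{1-\Re(G(p)\overline{\chi(p)})}p\Big)+O(K^{-1/2}).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:fixed} assuming Lemma~\ref{L:conductor} and Proposition~\ref{P:core}]
Put $\delta:=|c(1)|\in(0,1]$. Multiplying together functions with equal shifts preserves $G$ and lowers $\ell$, so we may assume that the shifts are distinct. By Theorem~\ref{T:TT1} we have $G\sim\chi$ for a primitive $\chi$, and Lemma~\ref{L:conductor} bounds its conductor. We can therefore apply Proposition~\ref{P:core} with some $K\ll H\delta^{-O(1)}$ for which the error term is at most $\delta/2$. The primes $p\le K^{48\ell}$ contribute at most $2\log\log K+O(1)$ to $\D(G,\chi)^2$. Hence
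$$
\delta^\ell\ll(\log(H/\delta))^2\,e^{-\D(G,\chi)^2}.
$$
In particular $M\le\D(G,\chi)^2<\infty$. If $\delta\ge e^{-M}$, then $\log(H/\delta)\le M+\log H$ and the asserted bound follows. If $\delta<e^{-M}$, the bound is trivial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:conductor}]
Take $V$ as in \eqref{E:iso}, and let $V'$ be its largest divisor coprime to $q$. For $b\in[q]^\ell$ put $r_b:=1+V'(b_1+\cdots+b_\ell)$. Then
$$
\E_{b\in[q]^\ell}\overline{\chi(r_b)}\,c(r_b)=\frac{\varphi(q)}q\,c(1)+O(\varepsilon).
$$
Translating $m$ gives $c(r_b)=\bL_m\prod_jf_j(m+h_j+V'\sum_i(h_j-h_i)b_i)$, where the $j$th factor does not depend on $b_j$. Applying the Cauchy--Schwarz inequality $\ell$ times and letting $\varepsilon\to0$, we get
$$
|c(1)|\le\frac q{\varphi(q)}\norm\chi_{U^\ell(\Z/q\Z)}.
$$
The Gowers norm factors over the prime powers $p^k\,\|\,q$, and each factor is at most $1$. So it suffices to bound each factor by $O(p^{-\eta'k})$ for some $\eta'=\eta'(\ell)>0$; the implied constant matters only for boundedly many prime powers if we halve $\eta'$.

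Let then $q=p^k$. We must estimate the average over $x$ and $t=(t_1,\ldots,t_\ell)$ of the product of the values $\chi(x+\epsilon\cdot t)$, $\epsilon\in\{0,1\}^\ell$, conjugated when $|\epsilon|$ is odd. Suppose that $k=1$. The sums $\epsilon\cdot t$ are distinct outside a proportion $O(1/p)$ of all $t$, and then the average over $x$ is $O(p^{-1/2})$ by Weil's bound.

Suppose that $k\ge2$, and put $i:=\lfloor k/2\rfloor$. Since $\chi$ is primitive, $y\mapsto\chi(1+p^{k-i}y)$ is a primitive additive character modulo $p^i$. Replace $x$ by $x+p^{k-i}y$ and average over $y$. Only those $(x,t)$ survive for which all $x+\epsilon\cdot t$ are units and
$$
\sum_\epsilon(-1)^{|\epsilon|}(x+\epsilon\cdot t)^{-1}\equiv0\pmod{p^i}.
$$
The numerator of this rational function is a non-zero integer polynomial depending only on $\ell$. It therefore vanishes modulo $p^i$ on a proportion $O(p^{-\eta''i})$ of all points, for some $\eta''=\eta''(\ell)>0$.
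\end{proof}

\section{Proof of Proposition~\ref{P:core}}\label{S:core}

\subsection{Setup}
We may assume that $h_1=0$ and that $K$ is large in terms of $\ell$. Put
$$
\gamma:=\frac1{6\ell},\qquad P_0:=K^{48\ell}=K^{8/\gamma}.
$$
Let $\CP$ be a finite set of primes larger than $P_0$, and let $\Pi$ be their product. It suffices to prove the proposition with the sum restricted to $\CP$, uniformly in $\CP$. No prime in $\CP$ divides $q$ or a non-zero difference $h_i-h_j$. For $E\in\N$ we define the sieve weights
$$
\beta_E(n):=\prod_{p\in\CP,\ p\nmid E}\frac p{p-1}\one_{p\nmid n},\qquad\beta:=\beta_1.
$$

Let $\pi_t$ be the law of $\prod_{p\in\CP}p^{k_p}$, where the $k_p$ are independent Poisson variables with means $t/p$. We write $\E$ also for expectation. The product of independent integers with laws $\pi_s$ and $\pi_t$ has law $\pi_{s+t}$. An integer $d$ with law $\pi_t$ divides $\Pi$ with probability $1-O(t^2/P_0)$, and for completely multiplicative $g$,
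\begin{equation}\label{E:laplace}
\E\,g(d)=\exp\Big(-t\sum_{p\in\CP}\frac{1-g(p)}p\Big).
\end{equation}
For $d\mid\Pi$ we have $\pi_1(\{d\})=\varrho/d$, where $\varrho:=\prod_{p\in\CP}e^{-1/p}$.

Functions on $\Z^n$, $n\le3$, are allowed to depend on an auxiliary parameter $N$, and are bounded uniformly in $N$. For such functions we put
$$
\bA F:=\lim_{N\to\mathcal U}\lE_{r_1\in[N]}\cdots\lE_{r_{n-1}\in[N]}\bL_mF(m,r_1,\ldots,r_{n-1}).
$$
This mean is invariant under translations and under the substitutions $m\mapsto m+hr_1$, $h\in\Z$. If $F$ has a period independent of $N$, then $\bA F$ is the limit of its mean values. For a set $I$ of coordinates, let $R_d^IF$ be obtained from $F$ by multiplying the coordinates in $I$ by $d$. Then
\begin{equation}\label{E:dilate}
\bA[R^I_dF]=\bA\Big[F(x)\prod_{i\in I}d\one_{d\mid x_i}\Big].
\end{equation}
We omit $I$ when it contains all coordinates. Functions on $\Z$ are extended by zero to $\mathbb Q$, and $\norm w_1$ is the mean value of $|w|$ for periodic $w$.

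\subsection{Regular functions}
For each $P=2^iP_0$, $i\ge0$, cut $(P,2P]$ into $\lceil P^\gamma\rceil$ intervals of equal length. We call the intersection of $\CP$ with one of them a \emph{block of scale $P$}. Such a block $\CQ$ satisfies $|\CQ|\ll P^{1-\gamma}$ and $\sum_{p\in\CQ}1/p\ll P^{-\gamma}$.

\begin{definition}
A function $u\colon\Z\to\U$ is \emph{regular} if for every block $\CQ$, of scale $P$, there is $s_0\in\N$ without prime factors in $\CQ$ for which the following holds. For each $s\in s_0\N$ and all $N$ large enough in terms of $s$, the set of words
$$
(u(m+sb))_{0\le b<P},\qquad m\in\Z,
$$
is a union of at most $\exp(P^{1-3\gamma})$ sets of diameter at most $P^{-\gamma/2}$ in the supremum norm.

For $E\in\N$, a function on $\Z^n$ is \emph{$E$-admissible} if it has the form
$$
F(x)=w(x)\prod_{i=1}^ku_i(\tau_iL_i(x)),\qquad k\le2\ell.
$$
Here the $u_i$ are regular, $\tau_i\in\frac1E\N$, the $L_i$ are linear forms with integer coefficients of modulus at most $H$, and $w$ is $E$-periodic with $\norm w_1\le1$. Only the $u_i$ may depend on $N$.
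\end{definition}

The mean of an admissible function is hardly affected by sieving or by a random dilation. It is important that the next estimates are uniform in $E$ and in the $\tau_i$.

\begin{lemma}\label{L:inv}
Let $F$ be $E$-admissible.
\begin{enumerate}[(i)]
\item For each coordinate $x_i$ we have $\bA[\beta_E(x_i)F(x)]=\bA F+O(K^{-4})$.
\item If $d$ has law $\pi_t$, then for each set $I$ of coordinates
$$
\E\,\one_{(d,E)=1}\big|\bA[R_d^IF]-\bA F\big|\ll(1+t)^2K^{-4}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout the proof we delete the divisors of $E$ from all blocks.

\emph{Step 1.} Let $\CQ$ be a block of scale $P$. For $p\in\CQ$, let $z_p$ be a $p$-periodic function on $\Z^n$ with mean $0$ and $\norm{z_p}_1\le2$. We claim that
\begin{equation}\label{E:block}
\sum_{p\in\CQ}|\bA[z_pF]|\ll P^{1-3\gamma/2}.
\end{equation}
After rotating each $z_p$ we may drop the absolute values. Write $F=wF_0$, where $F_0$ is the product of the regular factors. Choose $s\in\N$ that is $1$ modulo each $p\in\CQ$, and is divisible by $Es_0$ for each of the numbers $s_0$ attached to $u_1,\ldots,u_k$.

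For $b\in[0,2P)^n$ we have $|L_i(b)|\le6HP$. So, for given $x$, the function $b\mapsto u_i(\tau_iL_i(x+sb))$ either vanishes or is read off from $O(H)$ words of $u_i$ with step $\tau_is$. Recall that $H\le P^{\gamma/8}$. For large $N$ there is thus a family $\mathcal N$ of at most $\exp(P^{1-2\gamma})$ functions $\phi$ with values in $\U$, such that each function $b\mapsto F_0(x+sb)$ is uniformly within $O(P^{-\gamma/2})$ of a member of $\mathcal N$. By translation invariance,
$$
\bA[z_pF]=\bA\big[w(x)\,\E_{b\in[0,p)^n}z_p(x+b)F_0(x+sb)\big].
$$
Putting $Y_{p,\phi}(x):=\E_{b\in[0,p)^n}z_p(x+b)\phi(b)$, we get
$$
\Big|\sum_{p\in\CQ}\bA[z_pF]\Big|\le\bA\Big[|w|\max_{\phi\in\mathcal N}\Big|\sum_{p\in\CQ}Y_{p,\phi}\Big|\Big]+O(|\CQ|P^{-\gamma/2}).
$$
The function $Y_{p,\phi}$ is $p$-periodic, has mean $0$, and is bounded by $2$. The residues of $x$ modulo $E$ and modulo the primes in $\CQ$ are independent. By Hoeffding's inequality and the union bound, the first term on the right is $O(\sqrt{|\CQ|\log(2|\mathcal N|)})$. This proves \eqref{E:block}.

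\emph{Step 2.} For $p\in\CP$, $p\nmid E$, let $w_{p,0}$ and $w_{p,1}$ be non-negative $p$-periodic functions of mean $1$, with $\norm{w_{p,0}-1}_1\le2/p$. Let $\xi_p\in\{0,1\}$ be independent random variables with $\E\xi_p\le t/p$. We claim that
\begin{equation}\label{E:hybrid}
\E\Big|\bA\Big[F\prod_pw_{p,\xi_p}\Big]-\bA F\Big|\ll(1+t)^2K^{-4}.
\end{equation}
Insert the factors $w_\CQ:=\prod_{p\in\CQ}w_{p,\xi_p}$ one block at a time. When we reach a block $\CQ$ of scale $P$, we condition on the earlier blocks and absorb their factors into $w$. The resulting function $F'$ is admissible for a modulus without prime factors in $\CQ$. Put $\sigma:=\sum_{p\in\CQ}1/p$. There are three cases.
\begin{itemize}
\item If all $\xi_p$, $p\in\CQ$, vanish, then $\norm{w_\CQ-1-\sum_{p\in\CQ}(w_{p,0}-1)}_1\ll\sigma^2$.
\item For a given $p$, the probability that only $\xi_p$ is non-zero is at most $t/p$, and then $\norm{w_\CQ-w_{p,1}}_1\ll\sigma$.
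\item The remaining event has probability at most $t^2\sigma^2$, and $\norm{w_\CQ}_1=1$ always.
\end{itemize}
Apply \eqref{E:block} to $F'$, with $z_p=p(w_{p,0}-1)$ and with $z_p=w_{p,1}-1$. This gives
$$
\E|\bA[(w_\CQ-1)F']|\ll(1+t)^2P^{-3\gamma/2}.
$$
There are $O(P^\gamma)$ blocks of scale $P$, and $P_0^{-\gamma/2}=K^{-4}$. Summing over all blocks proves \eqref{E:hybrid}.

\emph{Step 3.} For (i), take $\xi_p=0$ and $w_{p,0}=\frac p{p-1}\one_{p\nmid x_i}$. For (ii), take $\xi_p=\one_{p\mid d}$, $w_{p,0}=1$, and $w_{p,1}=\prod_{i\in I}p\one_{p\mid x_i}$, and use \eqref{E:dilate} when $d\mid\Pi$. The other $d$ contribute $O(t^2/P_0)$, because $\norm{R_d^Iw}_1=\norm w_1$ when $(d,E)=1$.
\end{proof}

\subsection{Dual functions are regular}
Take $V$ as in \eqref{E:iso} with $\varepsilon=1/K$, and let $W$ be its largest divisor coprime to $\Pi$. Then $q\mid W$. From now on $L_j(m,r):=m+h_jr$. Define
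$$
\kappa(r):=\frac W{\varphi(W)}\one_{(r,W)=1}\overline{\chi(r)},\qquad
\Lambda(F_1,\ldots,F_\ell):=\bA\Big[\kappa(r)\beta(r)\prod_{j=1}^\ell F_j(L_j)\Big].
$$
By \eqref{E:iso},
\begin{equation}\label{E:step1}
c(1)=\Lambda(f_1,\ldots,f_\ell)+O(1/K).
\end{equation}
We also need the majorant $\theta(n):=\prod_{p\in\CP}e^{-1/p}(1+\one_{p\mid n})$.

\begin{lemma}\label{L:dual}
Fix $j\in[\ell]$. For $i\ne j$ suppose that $|F_i|\le\theta_i$, where $\theta_i$ is either $1$ or $\theta$. Let $\sum_{d\mid\Pi}|\lambda_d|\le1$, and put
$$
\Delta(m):=\lE_{r\in[N]}\kappa(r)\beta(r)\prod_{i\ne j}F_i(m+(h_i-h_j)r),\qquad B(m):=\sum_{d\mid\Pi}\lambda_d\,\Delta(dm).
$$
Then $\Delta$ and $B$ are $O(1)$ for large $N$, and $\psi\circ B$ is regular for every $K$-Lipschitz function $\psi\colon\C\to\U$.
\end{lemma}

\begin{proof}
Fix $m$ and $p\in\CP$, and let $r$ be uniform among the non-zero classes modulo $p$. The events $p\mid m+(h_i-h_j)r$, $i\ne j$, are disjoint, and each has probability at most $1/(p-1)$. Suppose that $k$ of the $\theta_i$ equal $\theta$. In the mean over $r$ of $\beta(r)\prod_{i\neq j}\theta_i(m+(h_i-h_j)r)$, the local factor at $p$ is then at most
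$$
e^{-k/p}\Big(1+\frac k{p-1}\Big)=1+O(p^{-2}),
$$
and the above events contribute $O(1/p)$ to it. Hence $\Delta=O(1)$ for large $N$, uniformly in $m$, and the same follows for $B$.

Now fix a block $\CQ$ of scale $P$. Define $\Pi'$, $\beta'$, and $\theta_i'$ by omitting the factors with $p\in\CQ$. Let $F_i'$ be $F_i$ restricted to the integers without prime factors in $\CQ$, so that $|F_i'|\le\theta_i'$. Let $\Delta'$ be obtained from $\Delta$ by replacing first each $F_i$ by $F'_i$, and then $\beta$ by $\beta'$. By the local computation, each replacement costs $O(P^{-\gamma})$ for large $N$, uniformly in $m$.

Put $Z:=\lceil P^{1/\ell}\rceil$. For $0\le b<Z^\ell$ write $b=b_1+\cdots+b_\ell$, where $b_i/Z^{i-1}$ is the $i$th digit of $b$ in base $Z$. Let $\mathcal C$ be the set of products $\phi_1(b)\cdots\phi_\ell(b)$, where $\phi_i$ takes values in $\U$ and does not depend on $b_i$.

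Take $s_0:=W\Pi'\prod_{i<i'}|h_i-h_{i'}|$ and fix $s\in s_0\N$. In the average defining $\Delta'(m+sb)$, substitute
$$
r\mapsto r-\sum_{i\ne j}\frac{sb_i}{h_i-h_j}.
$$
The error tends to $0$ as $N\to\infty$, uniformly in $m$ and $b$. The weight $\kappa\beta'$ is unchanged. The new argument of $F_i'$ does not depend on $b_i$, and is congruent to $m+(h_i-h_j)r$ modulo $\Pi'$. Dividing $F_i'$ by $\theta_i'$, we see that the integrand, as a function of $b$, is an element of $\mathcal C$ multiplied by
$$
|\kappa(r)|\beta'(r)\prod_{i\ne j}\theta_i'(m+(h_i-h_j)r).
$$
This weight has mean $O(1)$. Hence, for large $N$, all words $(\Delta(m+sb))_b$ lie within $O(P^{-\gamma})$ of $C_0\operatorname{conv}(\mathcal C)$, where $C_0=O(1)$. Applying this with the steps $ds$, $d\mid\Pi$, we get the same for the words of $B$.

It remains to cover $\operatorname{conv}(\mathcal C)$. Sample at random from a convex combination. Hoeffding's inequality and the union bound over $b$ show that the combination is uniformly within $P^{-\gamma}$ of an average of $O(P^{2\gamma}\log P)$ elements of $\mathcal C$. Each element of $\mathcal C$ is described by $\ell Z^{\ell-1}$ numbers in $\U$, which we round to accuracy $P^{-\gamma}$. So the words of $B$ are covered by
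$$
\exp\big(O(P^{1-1/\ell+2\gamma}\log^2P)\big)\le\exp(P^{1-3\gamma})
$$
sets of diameter $O(P^{-\gamma})$. Since $K\le P^{\gamma/8}$, the images of these sets under $\psi$ have diameter at most $P^{-\gamma/2}$.
\end{proof}

\subsection{Reduction to a Poisson model}
In the next lemma $d_1,\ldots,d_\ell$ are independent with law $\pi_1$, and $D:=d_1\cdots d_\ell$.

\begin{lemma}\label{L:model}
There are regular functions $u_1,\ldots,u_\ell$ such that
$$
|c(1)|\le\Big|\E\,\one_{D\mid\Pi}\,J(d_1,\ldots,d_\ell)\prod_{j=1}^\ell f_j(d_j)\Big|+O(1/K),
$$
where $J(d_1,\ldots,d_\ell):=\bA\big[\kappa(Dr)\prod_{j}u_j(DL_j/d_j)\big]$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the $u_j$.} Define
$$
\CS_jF(n):=\varrho\sum_{d\mid\Pi}f_j(d)F(n/d).
$$
If $|F|\le1$, then $|\CS_jF|\le\theta$. The function $\CS_j(\beta f_j)$ vanishes on the multiples of $p^2$, $p\in\CP$, and by multiplicativity it equals $\varrho\frac\Pi{\varphi(\Pi)}f_j$ elsewhere. Hence
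\begin{equation}\label{E:decomp}
\bA|f_j-\CS_j(\beta f_j)|\ll1/P_0.
\end{equation}

Suppose that $u_1,\ldots,u_{j-1}$ have been chosen. Apply Lemma~\ref{L:dual} with $F_i=\CS_iu_i$ for $i<j$, with $F_i=f_i$ for $i>j$, and with $\lambda_d=\varrho f_j(d)/d$. As a function of its $j$th entry $F$, the form $\Lambda$ equals $\bA[F\Delta]$. By \eqref{E:dilate} we have $\bA[\CS_jF\cdot\Delta]=\bA[FB]$. A constant multiple of $|B|$ is regular, so \eqref{E:decomp} and Lemma~\ref{L:inv}(i) give
$$
|\bA[f_j\Delta]|\le\bA[\beta|B|]+O(1/K)=\bA|B|+O(1/K).
$$
Put $u_j:=\overline B/\max(|B|,1/K)$. This is a $K$-Lipschitz function of $B$, so it is regular. Since $u_jB\ge|B|-1/K$, we get $|\bA[f_j\Delta]|\le\bA[\CS_ju_j\cdot\Delta]+O(1/K)$. After $\ell$ steps, \eqref{E:step1} yields
\begin{equation}\label{E:step2}
|c(1)|\le|\Lambda(\CS_1u_1,\ldots,\CS_\ell u_\ell)|+O(1/K).
\end{equation}

\emph{Step 2: removal of the sieve.} Expanding the $\CS_j$, we find that the form in \eqref{E:step2} equals
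$$
\E\prod_{j}\one_{d_j\mid\Pi}f_j(d_j)\cdot\bA\Big[\kappa(r)\beta(r)\prod_jd_j\one_{d_j\mid L_j}u_j(L_j/d_j)\Big].
$$
A prime in $\CP$ that divides two of the $L_j$ divides $r$. So only tuples with $D\mid\Pi$ contribute. For such a tuple and $0\le k\le\ell$, put $D_k:=d_1\cdots d_k$ and
$$
J_k:=\bA\Big[\kappa(D_kr)\prod_{j>k}d_j\one_{d_j\mid L_j}\prod_{j=1}^\ell u_j(D_kL_j/d_j)\Big].
$$
Under the weight $\prod_jd_j\one_{d_j\mid L_j}$, the variable $r$ is uniform modulo $D$. Replacing $\beta$ by $\beta_D$ therefore costs at most $\sum_{p\mid D}2/p$, which has expectation $O(1/P_0)$. The integrand of $J_0$ is $WD$-admissible, so we can remove $\beta_D$ by Lemma~\ref{L:inv}(i). Thus
$$
\Lambda(\CS_1u_1,\ldots,\CS_\ell u_\ell)=\E\,\one_{D\mid\Pi}J_0\prod_jf_j(d_j)+O(K^{-4}).
$$

\emph{Step 3: passage from $J_0$ to $J_\ell$.} Since $J_\ell=J$, it remains to show that
\begin{equation}\label{E:Jk}
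\E\,\one_{D\mid\Pi}|J_k-J_{k-1}|^2\ll K^{-4}\qquad(1\le k\le\ell).
\end{equation}
Fix the $d_j$, $j\ne k$, with squarefree product $D'$, and write $d=d_k$. Substitute $m\mapsto m-h_kr$, so that $L_j$ becomes $L'_j:=m+(h_j-h_k)r$. Put
$$
F(m,r):=\kappa(D_{k-1}r)\prod_{j>k}d_j\one_{d_j\mid L'_j}\prod_{j\ne k}u_j(D_{k-1}L'_j/d_j).
$$
This function does not depend on $d$. For $(d,D')=1$ we have
$$
J_{k-1}=\bA[u_k(D_{k-1}m)F(dm,r)],\qquad J_k=\bA[u_k(D_{k-1}m)F(dm,dr)].
$$
The first identity is \eqref{E:dilate}, and the second holds because $d_j\mid dL_j'$ if and only if $d_j\mid L_j'$. Let $\tilde F(m,r,r'):=F(m,r)\overline{F(m,r')}$. The Cauchy--Schwarz inequality in $m$ gives
$$
|J_k-J_{k-1}|^2\le\bA\big[\big(R_d^{\{m,r,r'\}}-R_d^{\{m,r\}}-R_d^{\{m,r'\}}+R_d^{\{m\}}\big)\tilde F\big].
$$
For each fixed $m$, the modulus of the periodic weight in $F$ has mean $1$ in $r$, because $h_j-h_k$ is invertible modulo $d_j$. Hence $\tilde F$ is $WD'$-admissible. By Lemma~\ref{L:inv}(ii), each of the four means differs from $\bA\tilde F$ by $O(K^{-4})$ on average over $d$. The main terms cancel, and \eqref{E:Jk} follows.
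\end{proof}

\subsection{The estimate in the Poisson model}

\begin{lemma}\label{L:poisson}
Let $J$ be as in Lemma~\ref{L:model}, and let $g_1,\ldots,g_\ell$ be completely multiplicative of modulus $1$. Then $\Theta:=\E\,J(d_1,\ldots,d_\ell)\prod_jg_j(d_j)$ satisfies
$$
|\Theta|\le\exp\Big(-\frac1\ell\sum_{p\in\CP}\frac{1-\Re(g_1\cdots g_\ell\overline\chi)(p)}p\Big)+O(K^{-1/2}).
$$
\end{lemma}

\begin{proof}
For functions of $(m,r)$ put $\langle v,v'\rangle:=\bA[|\kappa(r)|v\overline{v'}]$ and $\norm v^2:=\langle v,v\rangle$. For $0\le j\le\ell$, let $\CV_j$ be the convex hull of the functions
$$
\zeta\,\overline{\chi(r)}\prod_{i\le j}u_i(\tau_iL_i),\qquad\zeta\in\U,\ \tau_i\in\N.
$$
For $d$ composed of primes in $\CP$, the operator $R_d$ preserves $\CV_j$ and fixes $|\kappa|$. So Lemma~\ref{L:inv}(ii), with $E=W$, shows that for $v,v'\in\CV_j$ and $d$ with law $\pi_t$,
\begin{equation}\label{E:isometry}
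\E|\langle R_dv,R_dv'\rangle-\langle v,v'\rangle|+\E|\langle R_dv,1\rangle-\langle v,1\rangle|\ll(1+t)^2K^{-4}.
\end{equation}
For completely multiplicative $g$ of modulus $1$, put $T_t^gv:=\E\,g(s)R_sv$, where $s$ has law $\pi_t$.

Let $d_{j,k}$, for $j\in[\ell]$ and $k\in[K]$, be independent with law $\pi_1$. Put $Q_j:=\prod_kd_{j,k}$ and $\Psi_j:=u_j(Q_1\cdots Q_{j-1}L_j)$. Define random functions $v_j\in\CV_j$ by $v_0:=\overline{\chi(r)}$ and
\begin{equation}\label{E:vj}
v_j:=\E_{k\in[K]}\,g_j(d_{j,k})\,R_{Q_j/d_{j,k}}\big(\Psi_j\cdot R_{d_{j,k}}v_{j-1}\big).
\end{equation}
Unwinding the recursion and writing $Q:=Q_1\cdots Q_\ell$, we get
$$
v_\ell=\E_{k_1,\ldots,k_\ell\in[K]}\,\overline{\chi(Qr)}\prod_jg_j(d_{j,k_j})\,u_j(QL_j/d_{j,k_j}).
$$
For fixed $k_1,\ldots,k_\ell$, the integer $Q/\prod_jd_{j,k_j}$ has law $\pi_{\ell(K-1)}$ and is independent of the $d_{j,k_j}$. We remove this dilation by \eqref{E:isometry} and obtain $\Theta=\E\langle v_\ell,1\rangle+O(K^{-2})$. Removing instead the dilation $Q_\ell/d_{\ell,k}$ from \eqref{E:vj}, we obtain $\E\langle v_\ell,1\rangle=\E\langle\Psi_\ell\cdot T_1^{g_\ell}v_{\ell-1},1\rangle+O(K^{-2})$. Therefore
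\begin{equation}\label{E:start}
|\Theta|^2\le\E\norm{T_1^{g_\ell}v_{\ell-1}}^2+O(K^{-2}).
\end{equation}

We claim that for $0<t\le1$, $1\le j<\ell$, and every $g$ as above,
\begin{equation}\label{E:claim}
\E\norm{T_t^gv_j}^2\le\E\norm{T_{t/(1+t)}^{gg_j}v_{j-1}}^2+O(1/K).
\end{equation}
To prove this, condition on the $d_{i,k}$ with $i<j$. This fixes $v:=v_{j-1}$ and $\Psi:=\Psi_j$. Expand $\norm{T_t^gv_j}^2$ using \eqref{E:vj}, with indices $k,k'$. The terms $k=k'$ contribute $O(1/K)$. For $k\ne k'$ write $d=d_{j,k}$ and $d'=d_{j,k'}$, and remove the common dilation $Q_j/(dd')$ by \eqref{E:isometry}. Up to $O(K^{-2})$, the expectation of each such term is
$$
\Sigma:=\E\,g(s')\overline{g(s)}\,g_j(d)\overline{g_j(d')}\,\big\langle R_{s'd'}(\Psi\cdot R_dv),\,R_{sd}(\Psi\cdot R_{d'}v)\big\rangle,
$$
where $s,s'$ have law $\pi_t$, and $s,s',d,d'$ are independent.

Put $n:=sd$, $n':=s'd'$, and $\tilde g:=gg_j$, and consider the conditional expectation
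$$
Z_n:=\E\big[\tilde g(d)R_dv\ \big|\ sd=n\big]\in\CV_{j-1}.
$$
The scalar factor in $\Sigma$ equals $g(n')\overline{g(n)}\,\tilde g(d)\overline{\tilde g(d')}$. Conditioning on $n$ and $n'$ therefore gives
$$
\Sigma=\E\,g(n')\overline{g(n)}\,\big\langle R_{n'}(\Psi Z_n),R_n(\Psi Z_{n'})\big\rangle.
$$
Now $|\Psi|\le1$, and $n,n'$ are independent with law $\pi_{1+t}$. By the Cauchy--Schwarz inequality and \eqref{E:isometry},
$$
|\Sigma|\le\E\norm{R_{n'}Z_n}^2=\E\norm{Z_n}^2+O(K^{-4}).
$$

Given $n$, the divisor $d$ is obtained by keeping each prime factor of $n$, counted with multiplicity, independently with probability $1/(1+t)$. Let $d^*$ be a conditionally independent copy of $d$. Sort the prime factors according to whether they are kept in both copies, only in the first, or only in the second. By the splitting property of Poisson variables, $d=xy$ and $d^*=xy^*$, where $x,y,y^*$ are independent, $x$ has law $\pi_{1/(1+t)}$, and $y,y^*$ have law $\pi_{t/(1+t)}$. One more use of \eqref{E:isometry} gives
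$$
\E\norm{Z_n}^2=\E\,\tilde g(y)\overline{\tilde g(y^*)}\langle R_xR_yv,R_xR_{y^*}v\rangle=\norm{T^{\tilde g}_{t/(1+t)}v}^2+O(K^{-4}).
$$
This proves \eqref{E:claim}.

Starting from \eqref{E:start}, apply \eqref{E:claim} for $j=\ell-1,\ldots,1$, with $t=1/(\ell-j)$ and $g=g_{j+1}\cdots g_\ell$. We arrive at
$$
|\Theta|^2\le\norm{T_{1/\ell}^{g_1\cdots g_\ell}v_0}^2+O(1/K).
$$
Since $R_sv_0=\overline{\chi(s)}v_0$ and $\norm{v_0}=1$, the lemma follows from \eqref{E:laplace}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:core}]
For $j\in[\ell]$ and $p\in\CP$, let $g_j(p)$ be independent random points on the unit circle with means $f_j(p)$. Extend each $g_j$ completely multiplicatively. Since $|J|\le1$, and $D\mid\Pi$ with probability $1-O(1/P_0)$, Lemma~\ref{L:model} gives $|c(1)|\le|\E_g\Theta|+O(1/K)$.

Now apply Lemma~\ref{L:poisson}. The variables $y_p:=1-\Re(g_1\cdots g_\ell\overline\chi)(p)$ are independent, lie in $[0,2]$, and have means $1-\Re(G\overline\chi)(p)$. Hence
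$$
\E_g\exp\Big(-\sum_{p\in\CP}\frac{y_p}{\ell p}\Big)=\exp\Big(-\sum_{p\in\CP}\frac{1-\Re(G\overline\chi)(p)}{\ell p}+O(1/P_0)\Big).
$$
All error terms are uniform in $\CP$, so we may let $\CP$ exhaust the primes above $P_0$.
\end{proof}

\section{Proof of the optimality results}

\subsection{Proof of Proposition~\ref{P:sharp}}
(i) Let $\D(G,\chi)<\infty$. We may assume that the modulus $q$ of $\chi$ is even. Given cube roots of unity $z_p$, $p\mid q$, let $\psi(n)$ be the product of those $z_p$ for which $p^q\,\|\,n$. Take $f_1=G\overline\psi$, $f_2=\psi$, and $f_j=1$ for $j>2$. Suppose that $\delta=0$ for every choice of the $z_p$. Averaging over these choices with the weight $\prod_p\overline{z_p}$, we get
$$
\lE_{m\in\N}G(m)\one_B(m)=0,\qquad B:=\{m\colon p^q\,\|\,m+1\text{ for all }p\mid q\}.
$$
The set $B$ is a union of reduced classes modulo $\prod_{p\mid q}p^{q+1}$, and $\chi=\chi(-1)$ on $B$. So in the expansion of $\one_B$ into characters $\overline{\chi'}$, the coefficient of $\overline\chi$ is non-zero.

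We use the theorems of Delange and Hal\'asz \cite[Chapter~6]{E}. For $\chi'\ne\chi$, they show that $G\overline{\chi'}$ has mean value $0$. The function $g:=G\overline\chi$ is at finite distance from $1$, so
$$
\E_{m\in[X]}g(m)=\prod_{p\le X}\Big(1-\frac1p\Big)\sum_{k\ge0}\frac{g(p^k)}{p^k}+o(1).
$$
No factor vanishes, since $g$ is zero on even numbers. Thus the modulus of the product has a positive limit. For each $\varepsilon>0$, the part of the product over $X^\varepsilon<p\le Y$ tends to $1$ uniformly in $Y\le X$. Hence the logarithmic averages of $g$ stay away from $0$, a contradiction.

(ii) Fix a small $\vartheta>0$ and put $L:=M_0/(1-\cos\ell\vartheta)$. Take finite sets $\CP$ of primes with $\min\CP\to\infty$ and $\sum_{p\in\CP}1/p\to L$. Let every $f_j$ be the function $n\mapsto\prod_{p\in\CP,\,p\mid n}e^{i\vartheta}$. Then $M\to M_0$. For distinct shifts whose differences are smaller than $\min\CP$, the correlation of these periodic functions equals $\prod_{p\in\CP}(1-\ell(1-e^{i\vartheta})/p)$. By Markov's inequality, the shifts $a(n+n_j)$ have this property outside a set of $n$ whose upper density tends to $0$. So Theorem~\ref{T:F}(ii) gives $\delta\to\exp(-\ell L(1-\cos\vartheta))$. This tends to $e^{-M_0/\ell}$ as $\vartheta\to0$.\qed

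\subsection{Proof of Theorem~\ref{T:converse} when $\nu$ is not totally ergodic}
For some $q$ we can write $\nu=\frac12(\nu_++\nu_-)$, where $\nu_\pm$ are distinct $S^q$-invariant probability measures. By recurrence, almost every point has infinitely many ones in both directions. So there are integers $b_1<\cdots<b_\ell$ such that $\nu_+$ and $\nu_-$ give different masses to the event that the ones of $y$ in $[b_1,b_\ell]$ are exactly at $b_1,\ldots,b_\ell$.

Let $C_Q$ be the event that $y(b_1)=1$ and that the first $\ell$ ones in $[b_1,\infty)$ are at positions congruent to $b_1,\ldots,b_\ell$ modulo $Q$, in this order. As $Q\to\infty$, it converges almost everywhere to the previous event. Fix a multiple $Q$ of $q$ with $\nu_+(C_Q)\ne\nu_-(C_Q)$. The boundary of $C_Q$ has $\nu$-measure $0$.

We build a completely multiplicative function $g$ in stages. Let $t_0:=10$ and $g(p):=-1$ for $p\le t_0^4$. At stage $k$ put $Y_k:=e^{t_{k-1}}$ and $g(p):=-1$ for $t_{k-1}^4<p\le Y_k$. By Kronecker's theorem, there is $t_k>Y_k$ with $|p^{it_k}-g(p)|\le1/Y_k$ for all $p\le Y_k$. Put $g(p):=p^{it_k}$ for $Y_k<p\le t_k^4$. Then
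\begin{equation}\label{E:MRT}
\sup_{X\le t_k^4}\E_{m\in[X]}|g(m)-m^{it_k}|\le\frac1{Y_k}\sum_{p\le Y_k}\frac1{p-1}\to0.
\end{equation}
Also $\D(g,\lambda;Y_k)^2=o(\log\log Y_k)$, whereas $\D(\lambda,\chi n^{it};X)^2\ge(1-o(1))\log\log X$ for fixed $\chi$ and $t$. Hence $g\nsim\chi n^{it}$ for all $\chi$ and $t$.

Let $I_n:=[n^2,(n+1)^2)$. If $t_k^3\le n^2\le t_k^4$ for some $k\ge1$, let $\epsilon_n$ be the sign of $\cos(t_k\log n^2)$, taken to be $+$ at a zero. Otherwise put $\epsilon_n:=(-1)^n$. For $m\in I_n$ write $\epsilon(m):=\epsilon_n$. In the first case $t_k\log m$ varies by $O(t_k^{-1/2})$ on $I_n$. Since $t_k\to\infty$, it follows that $\epsilon$ has mean value $0$ on every arithmetic progression.

Choose $y\in\{0,1\}^\N$ at random, with independent restrictions to the $I_n$, the restriction to $I_n$ being distributed as under $\nu_{\epsilon_n}$. For each cylinder function $\phi$ and each bounded sequence $w$, the strong law of large numbers gives, almost surely,
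$$
\E_{m\in\N}\,w(m)\Big(\phi(S^my)-\int\phi\circ S^m\,d\nu_{\epsilon(m)}\Big)=0.
$$
The integral equals $\int\phi\,d\nu$ plus $\epsilon(m)$ times a $q$-periodic function. So $w=1$ shows that $y$ is almost surely generic for $\nu$. Next take $w(m)=g(m+b_1)\one_{Q\mid m}$, and approximate $C_Q$ from inside and outside by finite unions of cylinders. The mean of $e^{i\vartheta}\operatorname{sign}\cos\vartheta$ is $2/\pi$. Using \eqref{E:MRT}, we get almost surely
$$
\lim_{k\to\infty}\lE_{t_k^3\le m\le t_k^4}\,g(m+b_1)\one_{Q\mid m}\one_{C_Q}(S^my)=\frac{\nu_+(C_Q)-\nu_-(C_Q)}{\pi Q}\ne0.
$$
Fix such a $y$, and let $a$ enumerate the positions of its ones. Since $a(n)/n$ has a finite positive limit, the averages
$$
\lE_{n\in[X]}\,g(a(n+1))\prod_{j=1}^\ell\one_{a(n+j)\equiv b_j\ (\mathrm{mod}\ Q)}
$$
do not tend to $0$.

The indicator of a class modulo $p^k$ is a linear combination of functions $\psi(v)\chi(n/p^v)$, where $p^v\,\|\,n$, the function $\psi$ takes the values $0$ and $1$, and $\chi$ is a character modulo a power of $p$. Either $\psi(v)$ or $1-\psi(v)$ is a multiplicative function of $n$. So each indicator in the last display is a linear combination of multiplicative functions with values in $\U$, each of which agrees with a Dirichlet character at all primes not dividing $Q$. After expanding, at least one of the resulting correlations does not tend to $0$. The product of its functions agrees with $g$ times a character at all large primes, so it has the required property.\qed

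\subsection{Proof of Theorem~\ref{T:converse} when $\nu$ has positive entropy}
Let $y$ have law $\nu$, and let $\sigma_n$ be the conditional probability that $y(n)=1$, given $(y(k))_{k<n}$. Positive entropy means that $0<\sigma_0<1$ with positive probability. Given $y$, choose independent variables $U_n$, uniform on $[0,\sigma_n]$ if $y(n)=1$ and on $[\sigma_n,1]$ otherwise. Conditionally on the joint past, $U_n$ is uniform on $[0,1]$. So the signs $x(n):=\operatorname{sign}(\frac12-U_n)$ are independent and uniform. The law $\rho$ of $(x,y)$ is shift invariant, and
$$
\int x(0)y(0)\,d\rho=\E\min(\sigma_0,1-\sigma_0)>0.
$$

Fish \cite{Fi} proved that a completely multiplicative function $f$ with independent uniform signs at the primes is almost surely a normal sequence. Almost surely it also satisfies $f\nsim\chi n^{it}$ for all $\chi$ and $t$. Indeed, squaring shows that only $t=0$ could occur, and the law of large numbers excludes each of the countably many $\chi$. Fix such an $f$.

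Normality implies that, for each $j$, the consecutive disjoint blocks of $f$ of length $2^j$ are equidistributed. Choose multiples $X_j$ of $2^j$, with $X_{j+1}\ge (j+1)X_j$, such that for all $X\ge X_j$ the distribution of these blocks in $[X]$ is within $1/j$ of uniform in total variation. Tile $(X_j,X_{j+1}]$ by intervals $I$ of length $2^j$. Choose the restrictions $y|_I$ independently, according to $\rho$ conditioned on $x|_I=f|_I$. By the strong law of large numbers, $(f,y)$ is almost surely generic for $\rho$. Then $y$ is generic for $\nu$, and the sequence $a$ that enumerates its ones satisfies $\E_{n\in\N}f(a(n))>0$. This proves the theorem with $\ell=1$.\qed

\end{document}
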